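\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\PV}{P.V.\!\int}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\nn}{\mathsf n}
\newcommand{\mm}{\mathsf m}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Muskat problem without a bound on the slope]{Global well-posedness for the Muskat problem in critical spaces without a bound on the slope}
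\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stable Muskat problem has a unique global classical solution, in any dimension, if the second differences of the initial interface are small compared with the lengths of its chords. The threshold depends only on the dimension. This covers all small data in the largest critical space $\dot B^1_{\infty,\infty}$, including nowhere differentiable ones. For the 3D problem we also prove well-posedness in the endpoint Sobolev space $H^2(\R^2)$ with no Lipschitz assumption. It is local for arbitrary data and global when the $\dot H^2$ semi-norm is below an absolute constant, and uniqueness is unconditional. In the theorem of Gancedo and Lazar the slope had to be bounded, and the threshold decayed like its inverse cube.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Muskat problem describes two incompressible fluids in a porous medium. We consider fluids of equal viscosity filling $\R^{d+1}$, without surface tension, so that the 3D problem is the case $d=2$. The velocity, pressure and density obey Darcy's law and the conservation of mass,
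\[
u+\nabla P=-\varrho\,e_{d+1},\qquad \nabla\cdot u=0,\qquad \partial_t\varrho+u\cdot\nabla\varrho=0 .
\]
The density takes two values. In the stable regime the heavier fluid lies below the graph of a function $f(x,t)$. Set
\[
\delta_yf(x)=f(x+y)-f(x),\qquad E_yf=\delta_yf-y\cdot\nabla f,\qquad D_f(x,y)=\big(|y|^2+(\delta_yf(x))^2\big)^{1/2}.
\]
After a change of the unit of time, the contour equation of C\'ordoba and Gancedo \cite{CG} is
\[
(\cM):\qquad \partial_tf=\cN(f):=c_d\,\PV_{\R^d}\frac{E_yf(x)}{D_f(x,y)^{d+1}}\,dy,\qquad f(\cdot,0)=f_0 .
\]
The constant $c_d$ is chosen so that the linearization at $0$ is $\partial_tf+\Lambda f=0$, where $\Lambda=(-\Delta)^{1/2}$. In particular $c_2=1/2\pi$.

Local well-posedness in subcritical spaces is well understood, see \cite{CG,CGSV,AL,NP}. The equation is invariant under $f\mapsto\lambda^{-1}f(\lambda x,\lambda t)$. Among the critical spaces are $\dot W^{1,\infty}$, $\dot H^{1+d/2}$, $\dot B^1_{\infty,1}$ and the space of functions with gradient in $BMO$. All of them embed in the Zygmund class $\dot B^1_{\infty,\infty}$, which is the largest translation invariant Banach space with this scaling. Local solutions for large critical data of bounded slope were constructed in \cite{CNX,AN3D,XCCHN,AMW}. For the problem with surface tension, which is of third order, we refer to \cite{CHN}.

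Global existence requires some restriction on the data, since Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} showed that a smooth graph can turn over. It holds for data of moderate size in the Wiener or Lipschitz semi-norms \cite{CCGRS,Cam1,Cam2} and for small data in $\dot B^1_{\infty,1}$ \cite{Ng}. For large slopes, the following results are known.
\begin{itemize}
\item[-] In 2D, there are global solutions for monotone data \cite{DLL}, when $\sup f_0'\cdot\sup(-f_0')<1$ \cite{Cam1}, and when $\|f_0\|_{\dot H^{3/2}}$ is small in terms of the slope \cite{CL}. Alazard and Q.-H. Nguyen \cite{AN2D} proved well-posedness in $H^{3/2}(\R)$ with no condition on the slope.
\item[-] In 3D, Gancedo and Lazar \cite{GL} proved global well-posedness in $\dot H^2\cap\dot W^{1,\infty}$ under the condition
\begin{equation}\label{GLcond}
\|f_0\|_{\dot H^2}<c\,(1+\|\nabla f_0\|_{L^\infty}^2)^{-3/2}.
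\end{equation}
\item[-] Alazard and Q.-H. Nguyen \cite{AN3D} gave another proof of this result. They also allowed unbounded slopes, at the price of an extra weight $\log^{3/8}(2+|\xi|)$ in the $\dot H^2$ semi-norm. They left the endpoint $H^2(\R^2)$ open, and noted that it was not certain that their 2D theorem extends to 3D.
\end{itemize}

Our aim is to remove the slope from these statements and to measure smallness in a quantity weaker than the Zygmund semi-norm. There are two obstacles. Near a plane of slope $a$, the dissipation is of size $|a|^{-2}$ in the direction of $a$ and $|a|^{-1}$ in the other directions, so it is both degenerate and anisotropic. Moreover, for Zygmund data the velocity of the interface need not be bounded. We deal with the first obstacle by an affine change of variables, depending on the point and on the scale, which turns the linear part into $\Lambda$ and leaves a remainder that is quadratic uniformly in $a$. We deal with the second by letting the origin move with the flow.

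\section{Main results}

Let $S_yf=\delta_yf+\delta_{-y}f$ be the second difference. We measure the flatness of a continuous function by
\[
\beta(f)=\sup_{x,\;y\ne0}\frac{|S_yf(x)|}{D_f(x,y)}\ \le\ \sup_{x,\;y\ne0}\frac{|S_yf(x)|}{|y|}=:\|f\|_{\dot B^1_{\infty,\infty}} .
\]
Write $\jb a=(1+|a|^2)^{1/2}$ and $|y|_a=(|y|^2+(a\cdot y)^2)^{1/2}$, and fix $\alpha=3/4$. The regularity gained at time $t$ is measured by the scale invariant $C^{1,\alpha}$ quantity
\[
\gamma_t(f)=\sup_x\ \sup_{0<|y|_p\le\rho}\frac{\rho^\alpha|E_yf(x)|}{|y|_p^{1+\alpha}},\qquad\text{where } p=\nabla f(x),\quad \rho=\frac t{\jb p}.
\]

We impose no condition at infinity on the data. The integral in $(\cM)$ may then diverge at infinity, but only by a constant velocity, which we subtract. Let $k(y,s)=c_d\,(y,s)/|(y,s)|^{d+1}$ for $(y,s)\in\R^d\times\R$, and consider
\[
(\cM_*):\quad\left\{\begin{aligned}
&\partial_tf=U-V\cdot\nabla f,\qquad f(\cdot,0)=f_0,\\
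&(V,U)=W:=\PV\big[k(y,\delta_yf(x,t))-\mathbf 1_{|y|>1}\,k(y,\delta_yf_0(0))\big]\,dy .
\end{aligned}\right.
\]
Without the second term in the integral, this is $(\cM)$. Suppose that $f_0$ is an affine function plus $O(\jb x^\theta)$ with $\theta<1$, for instance that $f_0$ is bounded. Then the second term has a finite principal value $(V_\infty,U_\infty)$, and $f$ solves $(\cM)$ if and only if $f(x+tV_\infty,t)-tU_\infty$ solves $(\cM_*)$. For such data we identify the two problems.

An \emph{$\eta$-flat solution} on $[0,T]$ is a pointwise solution $f\in C(\R^d\times[0,T])\cap C^1(\R^d\times(0,T])$ of $(\cM_*)$ such that $\jb x^{-1/2}(f-f_0)$ is bounded and
\[
\beta(f(t))+\gamma_t(f(t))\le\eta\qquad\text{for }0<t\le T .
\]
It is global if this holds for every $T$.

\begin{theorem}\label{thmA}
Let $d\ge1$. There are $\eps_0,\eta_0,C>0$, depending only on $d$, such that for every continuous $f_0$ with $\eps:=\beta(f_0)\le\eps_0$ the Muskat problem has a unique global $\eta_0$-flat solution. This solution is $C\eps$-flat, and it depends continuously on $f_0$ for locally uniform convergence. If $f_0$ is Lipschitz, then for all $t>0$
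\begin{equation}\label{slope}
\big\langle\|\nabla f(t)\|_{L^\infty}\big\rangle\le(1+C\eps)\big\langle\|\nabla f_0\|_{L^\infty}\big\rangle .
\end{equation}
In particular, the theorem applies whenever $\|f_0\|_{\dot B^1_{\infty,\infty}}\le\eps_0$.
\end{theorem}

\begin{theorem}\label{thmB}
Let $d=2$.
\begin{enumerate}
\item[(i)] There is an absolute constant $\eps_1>0$ such that, if $\|\nabla^2f_0\|_{L^2}\le\eps_1$, then Theorem \ref{thmA} applies and, for all $t>0$,
\begin{equation}\label{energy}
\|\nabla^2f(t)\|_{L^2}^2+\frac1{8\pi}\int_0^t\!\!\iint\frac{|\delta_y\nabla^2f|^2}{D_f^3}\,dx\,dy\,dt'\le\|\nabla^2f_0\|_{L^2}^2 .
\end{equation}
\item[(ii)] For every $f_0\in H^2(\R^2)$ there is $T>0$ such that $(\cM)$ has a unique solution in $C([0,T];H^2)$. It belongs to $C((0,T];H^\infty)$. The time $T$ is uniform on a neighborhood of $f_0$. On this neighborhood the flow map is continuous in $H^2$ and Lipschitz for the $L^2$ distance.
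\item[(iii)] If $f_0\in H^2(\R^2)$ and $\beta(f_0)<\eps_0$, then this solution is global, however large $\|f_0\|_{\dot H^2}$ is, and it is the solution of Theorem \ref{thmA}.
\end{enumerate}
\end{theorem}

\begin{remark}
For $f_0\in\dot H^2\cap\dot W^{1,\infty}$ with $\|\nabla^2f_0\|_{L^2}\le\eps_1$, the bounds \eqref{slope} and \eqref{energy} give $f\in L^\infty(\R_+;\dot H^2\cap\dot W^{1,\infty})\cap L^2(\R_+;\dot H^{5/2})$. This is the regularity obtained in \cite{GL}, with the right side of \eqref{GLcond} replaced by a constant.
\end{remark}

\begin{remark}
Theorem \ref{thmA} appears to be new also in 2D. It applies to small multiples of the Weierstrass function $\sum_{j\ge0}2^{-j}\cos(2^jx_1)$. It also goes beyond the Zygmund class: if $\theta<1$ is close to $1$, it applies to $\lambda\,\mathrm{sgn}(x_1)|x_1|^\theta$ for every $\lambda\in\R$. By \cite{CCFGL}, the smallness assumption cannot be dropped.
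\end{remark}

\begin{remark}
We do not compute $\eps_0$, so our results do not contain the explicit thresholds of \cite{CCGRS,Cam1,Cam2}. The quantity propagated in Theorem \ref{thmA} is $\beta$. For general data we do not claim that the Zygmund semi-norm itself stays small.
\end{remark}

\begin{remark}
Several ingredients come from earlier work. Approximation by planes at every scale goes back to Reifenberg \cite{Re}. Caffarelli and Vasseur \cite{CV} removed a large drift by following the flow. The operator with frozen slope is used in \cite{AN3D,CNX}, and the kernel $K_f$ of Section \ref{sec:smooth} underlies the maximum principles of \cite{CCGRS,Cam2}. The idea of keeping the degenerate weight in the nonlinear terms of the energy estimate is due, in 2D, to \cite{AN2D}. What makes this possible in 3D is the weighted embedding of Lemma \ref{embedding}.
\end{remark}

The paper is organized as follows. Section \ref{sec:frames} rewrites the equation in moving frames, and Section \ref{sec:geom} collects the properties of flat graphs. Section \ref{sec:smooth} deals with smooth solutions. The central a priori estimate is proved in Section \ref{sec:apriori}, and it gives global existence in Section \ref{sec:exist}. Section \ref{sec:sob} contains the Sobolev energy inequality. The last section proves uniqueness and completes the proofs of both theorems.

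\section{A formulation of the Muskat problem in moving frames}\label{sec:frames}

Throughout the paper, $P.V.\int$ denotes the integral of the even part of the integrand, which will always converge absolutely. It is therefore compatible with linear changes of variables.

A \emph{frame} is a triple $(x_0,a,r)\in\R^d\times\R^d\times(0,\infty)$. We set $A=(\mathrm{Id}+a\otimes a)^{-1/2}$ and $b=Aa$, so that $\|A\|\le1$, $|b|\le1$, $\det A=\jb a^{-1}$ and $|Aw|_a=|w|$. The \emph{profile} of $f$ in this frame is
\[
g(z)=r^{-1}\big(f(x_0+rAz)-f(x_0)\big)-b\cdot z .
\]
Let $\nn(w,s)=|(Aw,\,b\cdot w+s)|$. Then $|\nn(w,s)-|w||\le|s|$, and
\[
D(z,w):=r^{-1}D_f(x_0+rAz,rAw)=\nn(w,\delta_wg(z)).
\]
We introduce three odd kernels, homogeneous of degree $-d$,
\[
k^1=\frac{c_d\,w}{\nn(w,s)^{d+1}},\qquad k^2=\frac{c_d\,s}{\nn(w,s)^{d+1}},\qquad k^3=k^2-\frac{c_d\,s}{|w|^{d+1}},
\]
and the integrals
\[
I^i(z)=\PV\big[k^i(w,\delta_wg(z))-k^i(w,\delta_wg(0))\big]\,dw .
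\]
Their convergence for flat solutions is checked in Lemma \ref{singular}. A \emph{trajectory} is a solution of $\dot x(t)=V(x(t),t)$. We denote by $\cX$ the set of sums of an affine function and a function in $H^\infty(\R^d)$.

\begin{prop}\label{formulation}
Let $f$ be an $\eta_0$-flat solution and $x(t)$ a trajectory. Fix $a$ and $r$, and let $g(\cdot,\tau)$ be the profile of $f(t)$ in the frame $(x(t),a,r)$, where $t=r\jb a\tau$. Then
\begin{equation}\label{eqg}
\partial_\tau g=I^2-I^1\cdot\nabla g .
\end{equation}
If $f(t)\in\cX$, this can be written as
\begin{equation}\label{eqg2}
\partial_\tau g+\Lambda g=Q+(\Lambda g)(0,\tau),\qquad Q=I^3-I^1\cdot\nabla g .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{formulation}]
Let $x_0=x(t)$ and $x=x_0+rAz$. The substitution $y=rAw$ gives
\begin{equation}\label{WI}
\jb a\big(W(x)-W(x_0)\big)=\big(AI^1(z),\ b\cdot I^1(z)+I^2(z)\big).
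\end{equation}
Since $\frac d{dt}f(x(t),t)=U(x(t),t)$, we have
\[
\partial_\tau g=\jb a\big[U(x)-U(x_0)-(V(x)-V(x_0))\cdot\nabla f(x)\big].
\]
As $A\nabla f(x)=b+\nabla g(z)$, this is \eqref{eqg}. Finally, $I^2-I^3=-\Lambda g(z)+\Lambda g(0)$.
\end{proof}

\section{Notations and geometry of flat graphs}\label{sec:geom}

We write $\Delta_yf=\delta_yf/|y|$, and $B_R$ is the closed ball of radius $R$ centered at $0$. Unless otherwise stated, $C$ and the constants in $\lesssim$ and $\approx$ depend only on $d$.

We use a small exponent $\kappa\in(0,1/60]$. In an exponent, $C\kappa$ stands for a multiple of $\kappa$ by a constant which depends on $d$ but not on $\kappa$. Finitely many such exponents occur, and we fix $\kappa=\kappa(d)$ so that all of them are at most $1/5$. We then choose $\eta_0$ small, and finally $\eps_0$. We always assume $\eta\le\eta_0$.

A bound $|E_wg|\lesssim|w|^{1+\alpha}$ implies that $\nabla g$ is $\alpha$-H\"older, by the identity
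\begin{equation}\label{holder}
w\cdot\delta_h\nabla g(z)=E_{h+w}g(z)-E_hg(z)-E_wg(z+h).
\end{equation}

\subsection{Lines and planes}

\begin{lemma}\label{lines}
Let $\beta(f)\le\eta$, $\lambda\ne0$ and $\lambda_*=\max(|\lambda|,1/|\lambda|)$. Then
\[
|\delta_{\lambda y}f(x)-\lambda\delta_yf(x)|\lesssim\eta\,|\lambda|\lambda_*^\kappa D_f(x,y),\qquad
\lambda_*^{-\kappa}\lesssim\frac{D_f(x,\lambda y)}{|\lambda|D_f(x,y)}\lesssim\lambda_*^\kappa .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lines}]
Let $\psi(\lambda)=\delta_{\lambda y}f(x)-\lambda\delta_yf(x)$. Let $m=\max_{[0,1]}|\psi|=|\psi(\lambda_0)|$ and $\mu=\min(\lambda_0,1-\lambda_0)$. Since $\psi$ vanishes at one of the points $\lambda_0\pm\mu$,
\[
m\le|S_{\mu y}f(x+\lambda_0y)|\le\eta\,(D_f(x,y)+2m).
\]
Hence $m\le2\eta D_f(x,y)$. It follows that $\Gamma(\lambda)=(y,\delta_{\lambda y}f(x)/\lambda)$ satisfies $|\Gamma(\lambda')-\Gamma(\lambda)|\le5\eta|\Gamma(\lambda)|$ when $\lambda'/\lambda\in[1/2,2]$. The same holds for $\lambda'=-\lambda$, by the definition of $\beta$. One goes from $1$ to $\lambda$ in $n\le2+\log_2\lambda_*$ such steps. For $\eta_0$ small, $(1+5\eta)^n-1\lesssim\eta2^{\kappa n}$ and $(1-5\eta)^n\ge2^{-\kappa n}$.
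\end{proof}

\begin{lemma}\label{planes}
There is $C_0\ge1$ with the following property. If $\beta(f)\le\eta$, then for all $x$ and $r>0$ there is $a\in\R^d$ such that
\[
|\delta_yf(x)-a\cdot y|\le C_0\eta r\qquad\text{on }\ \Omega=\{y:D_f(x,y)\le10r\},
\]
and $\Omega$ contains the ellipsoid $\{|y|_a\le9r\}$. We say that $a$ is \emph{adapted} at $(x,r)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{planes}]
The set $\Omega$ is a compact neighborhood of $0$. Choose $y_1,\dots,y_d\in\Omega$ maximizing $|\det(y_1,\dots,y_d)|$, and define $a$ by $a\cdot y_i=\delta_{y_i}f(x)$. By Cramer's rule, every point of $\Omega$ is $\sum\lambda_iy_i$ with $|\lambda_i|\le1$, so it is the barycenter of the $d$ points $d\lambda_iy_i$. By Lemma \ref{lines}, the bounds $D_f(x,y)\lesssim r$ and $|\delta_yf(x)-a\cdot y|\lesssim\eta r$ hold at these points. By the same lemma they pass, with a larger constant, from two points to the segment joining them. After $d-1$ steps we reach the barycenter.

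In particular $||y|_a-D_f(x,y)|\le C_0\eta r<r$ on $\Omega$. So the ellipsoid does not meet $\partial\Omega$, and it is contained in $\Omega$.
\end{proof}

\subsection{Bounds in a frame}

The next lemma says that a frame which fits the graph on the unit ball fits it at every place and scale, up to a small power.

\begin{lemma}\label{growth}
Let $\beta(f)\le\eta$, let $g$ be the profile of $f$ in a frame $(x_0,a,r)$, and assume that $\sigma:=\eta+\sup_{B_1}|g|\le1/2$.

\emph{(a)} There is $q\in\R^d$ such that $|g(z)-q\cdot z|\lesssim\beta(f)\jb z^{1+\kappa}$. Moreover $|S_wg(z)|\lesssim\beta(f)\jb z^{C\kappa}$ for $|w|\le1$.

\emph{(b)} Assume also that $f\in C^1$ and $\gamma_t(f)\le\eta$. Set $\tau=t/(r\jb a)$ and $\Theta=(1+|z|+|w|)(\tau+\tau^{-1})$. Then, for every $s$ in the closed interval with endpoints $w\cdot\nabla g(z)$ and $\delta_wg(z)$,
\begin{equation}\label{F1}
|s|\lesssim\sigma\Theta^{C\kappa}|w|,\qquad \nn(w,s)\gtrsim\Theta^{-C\kappa}|w| .
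\end{equation}
Furthermore,
\begin{equation}\label{F2}
|E_wg(z)|\lesssim\sigma\Theta^{C\kappa}|w|\min\big(1,(|w|/\tau)^\alpha\big).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{growth}]
Lemma \ref{lines} holds with $(g,D)$ in place of $(f,D_f)$, and $D(0,w)\approx1$ for $|w|=1$. Hence $|g(z)|\lesssim\sigma\jb z^{1+\kappa}$ and $D(0,z)\lesssim\jb z^{1+\kappa}$, while $D(0,z)\gtrsim|z|^{1-\kappa}$ for $|z|\ge1$.

Given $z$ and $w\ne0$, let $w'=Rw/|w|$, where $R$ is a large constant times $\jb z^2$. The triangle inequality in $\R^{d+1}$ gives $R^{1-\kappa}\lesssim D(z,w')\lesssim R^{1+\kappa}$, and we have $|\delta_{w'}g(z)|\lesssim\sigma R^{1+\kappa}$. Put $\Theta_0=\jb z+|w|+|w|^{-1}$. Lemma \ref{lines} with $\lambda=|w|/R$, for which $\lambda_*\lesssim\Theta_0^3$, yields
\begin{equation}\label{F0}
|\delta_wg(z)|\lesssim\sigma\Theta_0^{5\kappa}|w|,\qquad D(z,w)\gtrsim\Theta_0^{-5\kappa}|w| .
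\end{equation}

(a) Lemma \ref{planes}, with $\eta=\beta(f)$, gives $q$ such that $|g(z)-q\cdot z|\le C_0\beta(f)$ on $B_1$. Lemma \ref{lines} extends this bound along rays. The second claim follows from \eqref{F0}, since $|S_wg|\le\beta(f)(|w|+|\delta_wg|)$.

(b) Let $m=|\nabla g(z)|$ and $l=\tau(1+m)^{-2}$. The gradient of $f$ at $x_0+rAz$ is $p=a+A^{-1}\nabla g(z)$. Hence $\jb p\le(1+m)\jb a$, and $y=rAw$ satisfies $|y|_p\le(1+m)r|w|$. Thus $|y|_p/\rho\le|w|/l$, and the bound on $\gamma_t$ gives
\begin{equation}\label{small}
|E_wg(z)|\le\eta(1+m)|w|(|w|/l)^\alpha,\qquad D(z,w)\approx|Aw|_p\qquad\text{for }|w|\le l .
\end{equation}
Take $w$ of length $l$ parallel to $\nabla g(z)$. Then \eqref{F0} and \eqref{small} give
\[
m\lesssim\sigma(\jb z+l+l^{-1})^{5\kappa}\lesssim\sigma\big(\jb z(\tau+\tau^{-1})\big)^{5\kappa}(1+m)^{10\kappa}.
\]
Therefore $m\lesssim\sigma\Theta^{C\kappa}$ and $l+l^{-1}\lesssim\Theta^2$.

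This proves \eqref{F1} for $s=\delta_wg(z)$. Indeed, for $|w|\ge l$ we use \eqref{F0}. For $|w|\le l$ we use \eqref{small}, which shows in particular that $D(z,w)/|w|$ is comparable to its value at $lw/|w|$. By the intermediate value theorem, any other $s$ in the interval is $\lambda^{-1}\delta_{\lambda w}g(z)$ for some $\lambda\in(0,1]$, or the limit of this quantity as $\lambda\to0$. So \eqref{F1} follows by homogeneity. Finally, \eqref{F2} follows from \eqref{F1} and \eqref{small}.
\end{proof}

\begin{lemma}\label{singular}
Under the assumptions of Lemma \ref{growth}(b), the integrals $I^i$ converge. For $R\ge1$, $z,z'\in B_R$ and $i=1,2$,
\[
|I^i(z)-I^i(z')|\lesssim\sigma\big(R(\tau+\tau^{-1})\big)^{C\kappa}\min\big(1,(|z-z'|/\tau)^\alpha\big).
\]
For $i=3$ the same bound holds with $\sigma^2$ in place of $\sigma$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{singular}]
For a fixed frame and fixed $z$, the even part of the integrand is $O(|w|^{\alpha-d})$ near $0$ by \eqref{F2}, and $O(|w|^{1/5-d-1})$ at infinity by \eqref{F1}. So the integrals converge.

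Uniformly in $a$, the derivatives of order $j$ of $\nn^{-d-1}$ are $O(\nn^{-d-1-j})$. Hence, for $s$ as in \eqref{F1},
\begin{equation}\label{kernel}
|\partial_sk^i|+|w||\nabla_w\partial_sk^i|+|w||\nabla g(z)||\partial_s^2k^i|\lesssim\Theta^{C\kappa}|w|^{-d-1}.
\end{equation}
For $i=3$ there is an extra factor $\sigma$ on the right. In the last term it comes from $\nabla g$. The first two terms vanish at $s=0$, so we use the mean value theorem if $|s|\le|w|/2$. If $|s|>|w|/2$, then $\sigma\Theta^{C\kappa}\gtrsim1$ and there is nothing to prove.

Let $1=\sum_{j\in\mathbb Z}\varphi(2^{-j}|w|)$ be a smooth dyadic partition of unity. Set $k_j=\varphi(2^{-j}|w|)k^i$ and $I_j(z)=\int k_j(w,\delta_wg(z))\,dw$, so that $I^i(z)=\sum_j(I_j(z)-I_j(0))$. Taking $z+w$ as the variable of integration, we find
\[
\nabla I_j(z)=-\int\big(\nabla_wk_j+\nabla g(z)\,\partial_sk_j\big)(w,\delta_wg(z))\,dw .
\]
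Both integrals vanish if $\delta_wg(z)$ is replaced by $w\cdot\nabla g(z)$: the first integrand becomes odd, and the second becomes a gradient in $w$. By \eqref{kernel} and \eqref{F2}, we get on $B_R$
\[
|I_j|+2^j|\nabla I_j|\lesssim\sigma\big((R+2^j)(\tau+\tau^{-1})\big)^{C\kappa}\min\big(1,(2^j/\tau)^\alpha\big),
\]
with $\sigma^2$ if $i=3$. We multiply by $\min(1,2^{-j}|z-z'|)$ and sum over $j$. Bounding the last factor by $(2^j/\tau)^\alpha$ gives the H\"older estimate, since $\alpha+1/5<1$. The uniform estimate follows because the scales between $\tau$ and $R$ only contribute a logarithm.
\end{proof}

Let now $f$ be an $\eta_0$-flat solution on $[0,T]$. By continuity, the sets $\{D_{f(t)}(0,\cdot)\le10\}$ contain a fixed ball, so the slopes $a(t)$ adapted to $f(t)$ at $(0,1)$ are bounded. We apply the last two lemmas in the frames $(0,a(t),1)$ and use \eqref{WI}. This gives, with a constant $C'$ depending on $f$ and $T$,
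\begin{equation}\label{euclid}
\begin{gathered}
|\nabla f|+|W|+|\partial_tf|\le C'(\jb x/t)^{C\kappa},\\
|E_yf(x)|\le C'(\jb x/t)^{C\kappa}|y|\min\big(1,(|y|/t)^\alpha\big)\quad\text{for }|y|\le1 .
\end{gathered}
\end{equation}
Here $W(0,t)$ is estimated by means of $|\partial_sk|\lesssim|y|^{-d-1}$, which gives
\begin{equation}\label{W0}
|W(x,t)|\lesssim\int_{|y|<1}\frac{|S_yf(x,t)|}{|y|^{d+1}}\,dy+\int_{|y|>1}\frac{|\delta_yf(x,t)-\delta_yf_0(0)|}{|y|^{d+1}}\,dy .
\end{equation}
In particular $W$ is well defined, and it is continuous for $t>0$. By \eqref{euclid} and the Carath\'eodory existence theorem, through every point of $\R^d\times[0,T]$ there is a trajectory defined on $[0,T]$.

\subsection{Approximation}

The condition $\beta(f)\le\eps$ is not convex, so we regularize by a Whitney construction rather than by convolution.

\begin{lemma}\label{approx}
If $\eps=\beta(f)$ is small enough, there are $f^n\in\cX$ with $\beta(f^n)\lesssim\eps$ which converge to $f$ locally uniformly.
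\end{lemma}

\begin{proof}[Proof of Lemma \ref{approx}]
Consider the metric $\dist(x,x')=D_f(x,x'-x)$, and set
\[
r(x)=\tfrac1n+\tfrac1{100}(\dist(0,x)-n)_+ .
\]
Let $a_x$ be adapted at $(x,r(x))$. Let $\ell_x$ be the affine function of slope $a_x$ equal to $f$ at $x$, and let $\cE_x=\{x':|x'-x|_{a_x}\le r(x)\}$.

We have $\dist(x,\cdot)\le2r(x)$ on $\cE_x$. So if $\cE_x$ meets $\cE_{x'}$, then $r(x')/r(x)\in[0.9,1.1]$ and $\dist(x',\cdot)\le10r(x')$ on $\cE_x$. Hence $|\ell_x-\ell_{x'}|\lesssim\eps r(x)$ on $\cE_x$. It follows that $|(a_x-a_{x'})\cdot y|\lesssim\eps|y|_{a_x}$, and the norms $|\cdot|_{a_x}$ and $|\cdot|_{a_{x'}}$ are comparable.

Take a maximal family $(x_i)$ such that $\dist(x_i,x_j)\ge\frac14\min(r(x_i),r(x_j))$ for $i\ne j$. Let $\chi\ge0$ be smooth, equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. Set
\[
\chi_i(x)=\chi\big(|x-x_i|_{a_{x_i}}/r(x_i)\big),\qquad F=\sum\chi_i\ell_{x_i}\Big/\sum\chi_i .
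\]
By maximality $\sum\chi_i\ge1$. For the norm $|\cdot|_{a_x}$, the points $x_i$ such that $\cE_{x_i}$ meets $\cE_x$ are $r(x)/5$-separated and within $6r(x)$ of $x$, so their number is bounded. Therefore $F$ is smooth and, if $A_x$ is the matrix associated with $a_x$,
\begin{equation}\label{C2}
\big\|r(x)^{-1}(F-\ell_x)(x+r(x)A_x\,\cdot)\big\|_{C^2(B_1)}\lesssim\eps .
\end{equation}
This gives $|S_yF(x)|\lesssim\eps D_F(x,y)$ when $|y|_{a_x}\le r(x)$. Otherwise $D_f(x,y)\ge r(x)/2$, so $|F-f|\lesssim\eps r\lesssim\eps D_f(x,y)$ at the three points $x$, $x\pm y$, and the same bound follows. Thus $\beta(F)\lesssim\eps$.

It remains to truncate. Let $R=10n$, let $a$ be adapted to $f$ at $(0,R)$, and let $\ell(x)=f(0)+a\cdot x$. The function $G(z)=R^{-1}(F-\ell)(RAz)$ is $O(\eps)$ on $B_1$. If $1/4\le|z|\le1$ and $x=RAz$, then $r(x)\approx R$ and $|\ell-\ell_x|\lesssim\eps R$ on $\cE_x$. By \eqref{C2}, $G$ is $O(\eps)$ in $C^2$ on this annulus.

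Define $f^n$ by replacing $G$ with $G^*=\chi(|z|)G$. We must check that $|S_wG^*(z)|\lesssim\eps\,\nn(w,\delta_wG^*(z))$. For $|w|\ge1/8$ this follows from $G^*=O(\eps)$. For $|w|<1/8$, the segment $[z-w,z+w]$ either lies in $B_{1/2}$, where $G^*=G$, or lies outside $B_{1/4}$, where $G^*$ is $O(\eps)$ in $C^2$. So $\beta(f^n)\lesssim\eps$. Finally $f^n-\ell\in C_c^\infty$, and $|f^n-f|\lesssim\eps/n$ where $\dist(0,\cdot)\le n$.
\end{proof}

\section{The linearized operator and smooth solutions}\label{sec:smooth}

For $f\in\cX$ and $u\in H^\infty$, the derivative of $\cN$ at $f$ in the direction $u$ is
\[
\cL_fu=c_d\,\PV\Big(K_f\,\delta_yu-\frac{y\cdot\nabla u}{D_f^{d+1}}\Big)dy,\qquad
K_f=\frac1{D_f^{d+1}}\Big(1-(d+1)\frac{\delta_yf\,E_yf}{D_f^2}\Big).
\]
The drift disappears exactly from its quadratic form.

\begin{lemma}\label{identity}
We have $\displaystyle\int u\,\cL_fu\,dx=-\frac{c_d}2\iint K_f\,(\delta_yu)^2\,dx\,dy$.
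\end{lemma}

\begin{proof}[Proof of Lemma \ref{identity}]
Let $L_yu$ be the integrand in $\cL_fu$. Its even part belongs to $L^1_yL^2_x$, and $2uL_yu=L_y(u^2)-K_f(\delta_yu)^2$. So it suffices to show that $\int L_y(u^2)\,dx$ is odd in $y$.

Let $\Phi'(s)=\jb s^{-d-1}$. Since $E_yf/|y|=y\cdot(\nabla_x-\nabla_y)\Delta_yf$, the integrand in $\cN(f)$ equals $|y|^{-d}y\cdot(\nabla_x-\nabla_y)\Phi(\Delta_yf)$. Differentiating with respect to $f$ and integrating in $x$, we get
\[
\int L_y(u^2)\,dx=-|y|^{-d}\,y\cdot\nabla J(y),\qquad J(y)=\int\jb{\Delta_yf}^{-d-1}\Delta_y(u^2)\,dx .
\]
The translation $x\mapsto x+y$ shows that $J(-y)=-J(y)$, which concludes the proof.
\end{proof}

Results of the following type are well known, see \cite{CG,CGSV,NP,CNX}. We include a proof of the version that we need.

\begin{prop}\label{smooth}
Let $f_0=\ell+\phi_0$, with $\ell$ affine and $\phi_0\in H^\infty$. Then $(\cM)$ has a unique maximal solution $f=\ell+\phi$ with $\phi\in C^1([0,T^*);H^\infty)$. Suppose that $\|\nabla f\|_{C^\alpha}\le N$ on a bounded interval $[t_1,t_2)\subset[0,T^*)$. Then $t_2<T^*$, and for $\theta>0$ the norm $\|\phi\|_{H^m}$ is bounded on $[t_1+\theta,t_2]$ in terms of $m,N,\theta,t_2$ and $\|\phi(t_1)\|_{L^2}$.
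\end{prop}

\begin{proof}[Proof of Proposition \ref{smooth}]
Here constants depend on $N$ and $m$. We have $|K_f|\lesssim|y|^{-d-1}$, and $K_f\gtrsim|y|^{-d-1}$ for small $|y|$. By Lemma \ref{identity},
\begin{equation}\label{garding}
\int u\,\cL_fu\le-c\|u\|_{H^{1/2}}^2+C\|u\|_{L^2}^2 .
\end{equation}
We claim that, for every integer $m\ge0$,
\begin{equation}\label{tame}
(\cN(f),\phi)_{H^m}\le-c\|\phi\|_{H^{m+1/2}}^2+C\|\phi\|_{H^m}^2 .
\end{equation}
For $m=0$ we use $\cN(f)=\int_0^1\cL_{\ell+\lambda\phi}\phi\,d\lambda$. Let $\partial^n$ denote any derivative of order $n\ge1$. Then $\partial^n\cN(f)-\cL_f\partial^n\phi$ is a linear combination of terms
\begin{equation}\label{rem}
\int\Phi^{(j+1)}(\Delta_yf)\,\frac{E_y\partial^{n_0}\phi}{|y|}\prod_{i=1}^j\Delta_y\partial^{n_i}\phi\ \frac{dy}{|y|^d},
\end{equation}
where $j\ge1$, $n_1,\dots,n_j\ge1$, $\sum_{i\ge0}n_i=n$, and the number $j'$ of nonzero $n_i$ is at least $2$.

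Put $\theta_i=(n_i-\alpha)_+/(n-j'\alpha)$ and $p_i=2/\theta_i$, so that $\sum\theta_i=1$. Interpolating each dyadic block between $C^\alpha$ and $H^{n-1/2}$ gives
\[
\|\nabla\phi\|_{B^{s_i}_{p_i,\infty}}\lesssim\|\phi\|_{H^{n+1/2}}^{\theta_i},\qquad s_i=\alpha+\theta_i(n-\tfrac12-\alpha).
\]
We have $s_i>n_i$, because $j'\alpha>\frac12+\alpha$. Hence, for some $s>0$,
\begin{gather*}
\|\Delta_y\partial^{n_i}\phi\|_{L^{p_i}}\lesssim\jb y^{-1}\|\phi\|_{H^{n+1/2}}^{\theta_i}\quad(i\ge1),\\
\|E_y\partial^{n_0}\phi\|_{L^{p_0}}\lesssim|y|\min(1,|y|^s)\|\phi\|_{H^{n+1/2}}^{\theta_0}.
\end{gather*}
By H\"older's inequality, \eqref{rem} is bounded in $L^2$ by $C\|\phi\|_{H^{n+1/2}}$. With \eqref{garding} and Young's inequality, this proves \eqref{tame}.

Estimate \eqref{tame} also applies to the equation truncated by a sharp Fourier cutoff. For one $m>2+d/2$ it gives a uniform time of existence, and then it bounds all Sobolev norms on that interval. A solution is obtained by compactness. Uniqueness follows from \eqref{garding}, applied along the segment joining two solutions. On $[t_1,t_2)$, Gronwall's lemma bounds every Sobolev norm, so $t_2<T^*$. Finally, interpolation with the $L^2$ bound shows that $Y=\|\phi\|_{H^m}^2$ satisfies $Y'+cY^{1+1/(2m)}\le CY$ for $m\ge1$. This gives the last claim.
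\end{proof}

\section{A priori estimates}\label{sec:apriori}

We first show that a moving frame keeps fitting the graph for a time of order one.

\begin{lemma}\label{stay}
Fix $C_1\ge1$, and let $\eta_0$ be small in terms of $C_1$. Let $f$ be $\eta$-flat, and let $g$ be as in Proposition \ref{formulation} for $0\le\tau\le\tau_0$, where $\tau_0\le C_1$. If $\sup_{B_1}|g|\le2C_0\eta$ at one time, then $\sup_{B_1}|g|\le C(d,C_1)\eta$ at all times in $[0,\tau_0]$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{stay}]
The function $\sigma(\tau)=\eta+\sup_{B_1}|g(\cdot,\tau)|$ is continuous. As long as $\sigma\le1/2$, equation \eqref{eqg} and Lemmas \ref{growth} and \ref{singular} give $|\partial_\tau g|\le C(d,C_1)\tau^{-1/5}\sigma(\tau)$ on $B_1$. We conclude by Gronwall's lemma, forward and backward in time.
\end{proof}

\begin{prop}\label{apriori}
If a solution given by Proposition \ref{smooth} is $\eta$-flat on $[0,T]$, then it is $C(\beta(f_0)+\eta^2)$-flat on $[0,T]$.
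\end{prop}

\begin{proof}[Proof of Proposition \ref{apriori}]
Let $\eps=\beta(f_0)$. Fix $x_0$ and $t_0\in(0,T]$, and set $p=\nabla f(x_0,t_0)$ and $\rho=t_0/\jb p$.

\medskip\noindent\emph{Step 1: choice of the frames.} We take either $(a,r)=(p,\rho)$, or $r\ge\rho$ and $a$ adapted to $f(t_0)$ at $(x_0,r)$. Let $g$ be the profile along a trajectory ending at $(x_0,t_0)$, and let $\tau_0=t_0/(r\jb a)$. In both cases $|g(\cdot,\tau_0)|\le C_0\eta$ on $B_1$.

In the first case $\tau_0=1$. In the second case, take $y$ parallel to $p$ with $|y|=\rho/\jb p$, so that $D_f(x_0,y)\approx\rho$ at time $t_0$. For $\lambda=\tau_0(r/\rho)^2$ we have $|\lambda y|=r/\jb a$, hence $D_f(x_0,\lambda y)\le2r$. By Lemma \ref{lines}, either $\lambda\le1$ or $\lambda^{1/2}\rho\lesssim r$. So $\tau_0\le C_1$, with $C_1$ depending only on $d$.

By Lemma \ref{stay}, Lemmas \ref{growth} and \ref{singular} apply at all times with $\sigma\lesssim\eta$. Thus the source term in \eqref{eqg2} satisfies
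\begin{equation}\label{Q1}
|Q(z,\tau)|\lesssim\eta^2(\jb z/\tau)^{1/5}.
\end{equation}
Using also \eqref{holder} when $z'\in B_2$, and \eqref{Q1} when $z'\notin B_2$, we get
\begin{equation}\label{Q2}
|Q(z,\tau)-Q(z',\tau)|\lesssim\eta^2|z-z'|^\alpha\qquad\text{for } z\in B_1,\ z'\in\R^d,\ \tau\ge1/2 .
\end{equation}

The function $g$ is the sum of a fixed linear function and a smooth bounded function. Let $P_s$ be the Poisson kernel, which acts as the identity on linear functions. Duhamel's formula gives
\[
g(\tau_0)=P_{\tau_0}*g(0)+\int_0^{\tau_0}u_s\,ds+\text{const},\qquad u_s=P_s*Q(\tau_0-s).
\]
We shall use that $|\nabla^jP_s(z)|\lesssim(s+|z|)^{-d-j}$ for $j=1,2$.

\medskip\noindent\emph{Step 2: estimate of $\gamma_{t_0}$.} Take the first frame, and let $|\zeta|\le1$. The kernel $\nabla^2P_1$ annihilates affine functions, so Lemma \ref{growth}(a) gives $|\nabla^2P_1*g(0)|\lesssim\eps$ on $B_1$. For $s\ge1/2$, \eqref{Q1} gives $|\nabla^2u_s|\lesssim\eta^2(1-s)^{-1/5}$ on $B_1$. For $s\le1/2$ and $j=1,2$, the kernel $\nabla^jP_s$ has mean zero, so \eqref{Q2} gives $|\nabla^ju_s|\lesssim\eta^2s^{\alpha-j}$ on $B_1$. Therefore
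\[
|E_\zeta g(0,1)|\lesssim(\eps+\eta^2)|\zeta|^2+\eta^2\int_0^{1/2}\min\big(|\zeta|s^{\alpha-1},|\zeta|^2s^{\alpha-2}\big)\,ds\lesssim(\eps+\eta^2)|\zeta|^{1+\alpha}.
\]
For $y=\rho A\zeta$ we have $|y|_p=\rho|\zeta|$ and $E_yf(x_0,t_0)=\rho E_\zeta g(0,1)$. Hence $\gamma_{t_0}(f(t_0))\lesssim\eps+\eta^2$.

\medskip\noindent\emph{Step 3: estimate of $\beta$.} If $|y|_p\le\rho$, Step 2 gives
\[
|S_yf(x_0,t_0)|\lesssim(\eps+\eta^2)|y|_p\lesssim(\eps+\eta^2)D_f(x_0,y).
\]
If $|y|_p>\rho$, then $D_f(x_0,y)\gtrsim\rho$ by Lemma \ref{lines}. We take the second frame with $r=\max(\rho,2D_f(x_0,y))\approx D_f(x_0,y)$. Then $y=rA\zeta$ with $|\zeta|\le1$. By Lemma \ref{growth}(a), $|P_{\tau_0}*S_\zeta g(0)|\lesssim\eps$ at the origin. By \eqref{Q1}, $\int_0^{\tau_0}|u_s|\,ds\lesssim\eta^2$ on $B_1$. Hence
\[
|S_yf(x_0,t_0)|=r|S_\zeta g(0,\tau_0)|\lesssim(\eps+\eta^2)D_f(x_0,y).\qedhere
\]
\end{proof}

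\section{Slope control and global existence}\label{sec:exist}

\begin{lemma}\label{slopelemma}
Let $f$ be an $\eta$-flat solution, $t>0$ and $p=\nabla f(x,t)$. There are $x'$ and $y$ with $|y|=t/\jb p^2$ such that $(1-C\eta)\jb p\le\jb{\Delta_yf_0(x')}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{slopelemma}]
Take $(a,r)=(p,\rho)$ and a trajectory from a point $(x',0)$ to $(x,t)$. Write $p=|p|e$ with $|e|=1$, and let $y=\rho Ae=\rho e/\jb p$. Then $\Delta_yf_0(x')=|p|+\jb p\,g(e,0)$, and $|g(e,0)|\lesssim\eta$ by Lemma \ref{stay}.
\end{proof}

\begin{lemma}\label{compact}
Let $f^n$ be global $\eta$-flat solutions of $(\cM_*)$ whose data converge locally uniformly to $f_0$. Then a subsequence converges locally uniformly on $\R^d\times[0,\infty)$ to a global $\eta$-flat solution with datum $f_0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{compact}]
Fix $T$, and let $a$ be adapted to $f_0$ at $(0,T)$. Let $x^n(t)$ be a trajectory of $f^n$ starting from $0$, and let $g^n$ be the profile in the frame $(x^n(t),a,T)$. For large $n$ we have $|g^n(\cdot,0)|\le2C_0\eta_0$ on $B_1$. By Lemma \ref{stay}, the bounds of Lemmas \ref{growth} and \ref{singular} hold for $g^n$ when $t\le T$, uniformly in $n$. Integrating \eqref{eqg} in time, we get
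\[
|\delta_yf^n(x^n(t),t)-\delta_yf_0^n(0)|\le C'\jb y^{1/5},
\]
with $C'$ independent of $n$. By \eqref{W0}, $|W^n(x^n(t),t)|\le C't^{-C\kappa}$. So the trajectories are uniformly bounded, and \eqref{euclid} holds for $f^n$ uniformly in $n$. In particular,
\begin{equation}\label{initial}
|f^n(x,t)-f^n_0(x)|\le C't^{4/5}\jb x^{1/5}.
\end{equation}

By \eqref{holder}, the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence converges locally uniformly, and so do the gradients for $t>0$. The bound on $\beta+\gamma_t$ passes to the limit. Locally in $x$ and $t>0$, the even part of the integrand defining $W^n$ is dominated by $C'|y|^{\alpha-d}$ for $|y|<1$ and by $C'|y|^{1/5-d-1}$ for $|y|>1$. Hence $W^n$ and $\partial_tf^n$ converge locally uniformly for $t>0$, and the limit solves $(\cM_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}: existence]
Assume first that $f_0\in\cX$, and let $f$ be the maximal smooth solution. The quantity $\beta(f(t))$ is continuous in time, because $\nabla f$ is continuous with values in $L^\infty$. Since $\nabla^2f$ is also continuous with values in $W^{1,\infty}$, Taylor's formula shows that $\gamma_t(f(t))$ is continuous and tends to $0$ as $t\to0$.

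Let $\eta(T)$ be the supremum over $(0,T]$ of their sum. By Proposition \ref{apriori}, $\eta(T)\le\eta_0$ implies $\eta(T)\le C(\eps+\eta(T)^2)$. If $C\eta_0\le1/2$ and $2C\eps<\eta_0$, a continuity argument gives $\eta(T)\le2C\eps$ for all $T<T^*$. By Lemma \ref{slopelemma}, $\nabla f$ is bounded. The bound on $\gamma_t$ and \eqref{holder} then control $\|\nabla f\|_{C^\alpha}$ away from $t=0$. So $T^*=\infty$ by Proposition \ref{smooth}.

For general $f_0$ we decrease $\eps_0$ and combine Lemmas \ref{approx} and \ref{compact}. This gives a global $C\eps$-flat solution. Estimate \eqref{slope} follows from Lemma \ref{slopelemma}.
\end{proof}

\section{Sobolev energy inequality}\label{sec:sob}

In this section $d=2$, $f\in\cX$ and $\|\nabla^2f\|_{L^2}\le M$. No flatness is assumed. Constants may depend on $M$, but not on the slope. We set
\begin{gather*}
\omega(x,y)=\jb{\Delta_yf(x)}^{-3},\qquad d\mu=\frac{dx\,dy}{D_f^3}=\omega\,\frac{dx\,dy}{|y|^3},\qquad \mm_yu(x)=\int_0^1u(x+\lambda y)\,d\lambda,\\
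\cD(u)=\iint|\delta_yu|^2\,d\mu,\qquad G_u(x)^2=\int\frac{|\delta_yu(x)|^2}{D_f(x,y)^3}\,dy .
\end{gather*}

\subsection{A weighted embedding}

Let $u_B$ be the mean of $u$ on a disc $B$. By the trace and Poincar\'e inequalities,
\begin{equation}\label{trace}
\mm_y\big(|u-u_B|\big)(x)\le C\|\nabla u\|_{L^2(B)}
\end{equation}
if $B$ contains $[x,x+y]$ and has radius at most $10|y|$. Comparing the means on a chain of discs of doubling radii, we get
\begin{equation}\label{chain}
\mm_{\lambda y}\big(|u-\mm_yu(x)|\big)(x')\le C(1+|\log|\lambda||)\|\nabla u\|_{L^2}\quad\text{if }|x-x'|\le10(1+|\lambda|)|y| .
\end{equation}
These constants are absolute. We apply this to $u=\nabla f$, noting that $\delta_yf=y\cdot\mm_y\nabla f$. It gives $\|f\|_{\dot B^1_{\infty,\infty}}\le C\|\nabla^2f\|_{L^2}$ and, for $x'$ as in \eqref{chain},
\begin{equation}\label{weight}
\omega(x,y)\lesssim(1+|\log|\lambda||)^3\,\omega(x',\lambda y).
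\end{equation}
The weight depends strongly on the direction of $y$. For this reason we shall only compare parallel chords. The next lemma replaces the embedding $\dot H^{3/2}\hookrightarrow\dot B^{1/2}_{\infty,2}$ used in \cite{GL}.

\begin{lemma}\label{embedding}
If $u$ is bounded and $\nabla u\in H^\infty$, then $\|G_u\|_{L^\infty}^2\lesssim\cD(\nabla u)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{embedding}]
Let $q(x,y)=\mm_y\delta_yu(x)$, and let $o(x,y)$ be the $L^2$ norm of $\delta_y\nabla u$ on the disc of center $x$ and radius $4|y|$. By \eqref{trace}, the numbers $q(x+iy,y)$ with $|i|\le2$ differ from each other by at most $Co(x,y)$. For the centered mean $c_y=\frac12(\mm_y+\mm_{-y})$, direct computation gives
\begin{align*}
c_{2y}u(x)-c_yu(x)&=\tfrac14\big(q(x,y)-q(x-2y,y)\big),\\
q(x,2y)&=\tfrac12\big(q(x,y)+2q(x+y,y)+q(x+2y,y)\big),\\
\delta_yc_yu(x)&=\tfrac12\big(q(x,y)+q(x-y,y)\big).
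\end{align*}
The first identity gives $|u(x)-c_yu(x)|\lesssim\sum_{j<0}o(x,2^jy)$. The second gives $|q(x,2y)-2q(x,y)|\lesssim o(x,y)$. Since $q$ is bounded, it follows that $|q(x,y)|\lesssim\sum_{j\ge0}2^{-j}o(x,2^jy)$. With the third identity, we obtain
\[
|\delta_yu(x)|\lesssim\sum_{j\in\mathbb Z}\min(1,2^{-j})\big(o(x,2^jy)+o(x+y,2^jy)\big).
\]
Let $Z(y)^2=\int|\delta_y\nabla u(x')|^2\omega(x',y)\,dx'$. By \eqref{weight},
\[
\omega(x,y)^{1/2}|\delta_yu(x)|\lesssim\sum_{j\in\mathbb Z}\min(1,2^{-j})(1+|j|)^{3/2}Z(2^jy).
\]
The norm of $Z(2^j\cdot)$ in $L^2(|y|^{-3}dy)$ equals $2^{j/2}\cD(\nabla u)^{1/2}$, so the series converges in this space.
\end{proof}

\subsection{Estimates in $\dot H^2$ and $\dot H^3$}

\begin{lemma}\label{H2H3}
Let $v=\nabla f$ and $h=\nabla^2f$. Then
\begin{align}
(\nabla^2\cN(f),h)_{L^2}&\le-\tfrac{c_2}4\cD(h)+C\|hG_v\|_{L^2}^2,\label{H2}\\
(\nabla^3\cN(f),\nabla h)_{L^2}&\le-\tfrac{c_2}4\cD(\nabla h)+C\,\cD(h)\|\nabla h\|_{L^2}^2 .\label{H3}
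\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{H2H3}]
Set $e_u(x,y)=|\delta_yu(x)|+\int_0^1|\delta_{\lambda y}u(x)|\,d\lambda$. Then
\[
|E_yu|\le D_f\,e_{\nabla u},\qquad |\delta_yu|\le D_f\,\mm_y|\nabla u| .
\]
For $\theta\in[0,1]$, the quantity $e_u(x-\theta y,y)$ is bounded by a sum of values and averages of $|\delta_{\lambda y}u(x)|$ with $|\lambda|\le1$. By \eqref{weight} and the change of variables $y'=\lambda y$,
\[
\int\frac{|\delta_{\lambda y}u(x)|^2}{D_f(x-\theta y,y)^3}\,dy\lesssim|\lambda|(1+|\log|\lambda||)^3G_u(x)^2\lesssim G_u(x)^2 .
\]
Consequently, for any function $\varphi$ and any $\theta\in[0,1]$,
\begin{equation}\label{schur}
\begin{gathered}
\|e_u\|_{L^2(\mu)}\lesssim\cD(u)^{1/2},\\
\|\varphi(x+\theta y)\,e_u\|_{L^2(\mu)}+\|e_u\,\mm_y\varphi\|_{L^2(\mu)}\lesssim\|\varphi G_u\|_{L^2}.
\end{gathered}
\end{equation}
We have $|D_f^3K_f-1|\le3e_v$ and $|\delta_yu|\le|u(x)|+|u(x+y)|$. So Lemma \ref{identity} and \eqref{schur} give
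\begin{equation}\label{lin}
\int u\,\cL_fu\le-\tfrac{c_2}2\cD(u)+C\|uG_v\|_{L^2}\cD(u)^{1/2}.
\end{equation}

The $j$-th derivative of $s\mapsto|(y,s)|^{-3}$ is $O(|(y,s)|^{-3-j})$. Hence
\[
|\nabla^2\cN(f)-\cL_fh|\lesssim\int\Big(\frac{|E_yv||\delta_yv|}{D_f^4}+\frac{|E_yf||\delta_yv|^2}{D_f^5}\Big)dy\le\int\big(e_ve_h+e_v^2\,\mm_y|h|\big)\frac{dy}{D_f^3}.
\]
We multiply by $|h(x)|$, integrate, and use the Cauchy--Schwarz inequality in $L^2(\mu)$. By \eqref{schur}, the result is at most $C\|hG_v\|_{L^2}\cD(h)^{1/2}+C\|hG_v\|_{L^2}^2$. With \eqref{lin} and Young's inequality, this proves \eqref{H2}.

In the same way, $|\nabla^3\cN(f)-\cL_f\nabla h|$ is bounded by a constant times
\begin{multline*}
\int\Big(\frac{|E_yh||\delta_yv|+|E_yv||\delta_yh|}{D_f^4}+\frac{|E_yv||\delta_yv|^2+|E_yf||\delta_yv||\delta_yh|}{D_f^5}+\frac{|E_yf||\delta_yv|^3}{D_f^6}\Big)dy\\
\lesssim\int\big(e_ve_{\nabla h}+e_h^2+e_ve_h\,\mm_y|h|+e_v^2\,\mm_y(|h|^2)\big)\frac{dy}{D_f^3}.
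\end{multline*}
By \eqref{schur}, its integral against $|\nabla h|$ is at most $C\|\nabla h\|_{L^2}$ times
\[
\|G_v\|_{L^\infty}\cD(\nabla h)^{1/2}+\|G_h\|_{L^\infty}\cD(h)^{1/2}+\|G_v\|_{L^\infty}\|G_h\|_{L^\infty}\|h\|_{L^2}+\|G_v\|_{L^\infty}^2\|h\|_{L^4}^2 .
\]
By Lemma \ref{embedding} and the inequality $\|h\|_{L^4}^2\lesssim\|h\|_{L^2}\|\nabla h\|_{L^2}$, this sum is at most $C\cD(h)^{1/2}\cD(\nabla h)^{1/2}+C\cD(h)\|\nabla h\|_{L^2}$. Together with \eqref{lin}, this proves \eqref{H3}.
\end{proof}

Take $M=1$. By \eqref{H2} and Lemma \ref{embedding}, a smooth solution satisfies
\[
\frac d{dt}\|h\|_{L^2}^2+\frac1{4\pi}\cD(h)\le C\|h\|_{L^2}^2\,\cD(h)
\]
as long as $\|h\|_{L^2}\le1$, with $C$ absolute. So \eqref{energy} holds for all $f_0\in\cX$ with $\|\nabla^2f_0\|_{L^2}\le2\eps_1$, if $\eps_1$ is a small absolute constant. We take $\eps_1$ so small that such data also satisfy $\beta(f_0)<\eps_0$.

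\section{Uniqueness and end of the proofs}

\subsection{Flat solutions}

\begin{proof}[Proof of Theorem \ref{thmA}: uniqueness and continuity]
Let $f$ and $\tilde f$ be $\eta_0$-flat solutions on $[0,T]$ with the same datum. Set $u=f-\tilde f$ and $\psi=\jb x^{1/2}$. Constants denoted by $C'$ may depend on $f$, $\tilde f$ and $T$. By \eqref{euclid}, $|u|\le C't^{4/5}\jb x^{1/5}$. Let
\[
m(t)=\nu\,t^{1/2}\exp(Lt^{4/5}),
\]
where $L$ will be chosen large, and $\nu>0$ is so small that $m\le\eta_0$ on $[0,T]$. We claim that $|u|<m\psi$ for $0<t\le T$. Letting $\nu\to0$ then gives $u=0$.

Suppose that the claim fails. By the bound on $u$, there are a first time $t>0$ and a point $x$ at which $|u|=m\psi$. Exchanging $f$ and $\tilde f$ if necessary, we may assume that $u=m\psi$ there. At this point $\partial_tu\ge m'\psi$, and the gradients $p=\nabla f$ and $\tilde p=\nabla\tilde f$ satisfy $p-\tilde p=m\nabla\psi$. In particular $|p-\tilde p|\le\eta_0$.

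Let $H(y,s)=(-p,1)\cdot k(y,s)$, and let $K(y)$ be the mean of
\[
\partial_sH(y,s)=\frac{c_d}{|(y,s)|^{d+1}}\Big(1-(d+1)\frac{s\,(s-p\cdot y)}{|(y,s)|^2}\Big)
\]
over $s$ between $\delta_y\tilde f(x)$ and $\delta_yf(x)$. Subtracting the two equations gives
\begin{equation}\label{diff}
\partial_tu=\PV K(y)\,\delta_yu\,dy-m\,\tilde V\cdot\nabla\psi .
\end{equation}

We first estimate the negative part $K^-$. Each such $s$ lies between $\delta_yf$ and $p\cdot y$, or between $p\cdot y$ and $\tilde p\cdot y$, or between $\tilde p\cdot y$ and $\delta_y\tilde f$. We apply \eqref{F1}, with $z=0$ and $\tau=1$, to $f$ in the frame $(x,p,\rho)$ and to $\tilde f$ in the frame $(x,\tilde p,t/\jb{\tilde p})$. Since $|y|_p\approx|y|_{\tilde p}$ and $\jb p\approx\jb{\tilde p}$, we obtain, with $\lambda=|y|_p/\rho$,
\[
|s-p\cdot y|\lesssim\eta_0\jb\lambda^{C\kappa}|y|_p,\qquad |(y,s)|\gtrsim\jb\lambda^{-C\kappa}|y|_p .
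\]
Thus $K\ge0$ for $\lambda\le1$, and $K^-\lesssim\eta_0\lambda^{1/5}|y|_p^{-d-1}$ for $\lambda>1$. It follows that
\begin{equation}\label{Kminus}
\int K^-\,dy\le\frac{C\eta_0}{\jb p\rho}=\frac{C\eta_0}t\le\frac1{4t}.
\end{equation}

The function $m\psi-u$ takes values in $[0,2m\psi]$ and vanishes at $x$. Hence
\[
K\delta_yu\le mK\delta_y\psi+2mK^-|\delta_y\psi|+2mK^-\psi(x).
\]
Let $r_1=\min(1,t/\jb p^2)$, so that $K^-=0$ for $|y|\le r_1$. We have $|\partial_s^jH|\lesssim\jb p|y|^{-d-j}$, and $\partial_sH$ is even in $(y,s)$. Therefore
\[
|K(y)|\lesssim\frac{\jb p}{|y|^{d+1}},\qquad |K(y)-K(-y)|\lesssim\jb p\,\frac{|S_yf|+|S_y\tilde f|}{|y|^{d+2}} .
\]
Moreover $|\delta_y\psi|\lesssim\min(|y|,|y|^{1/2})$ and $|S_y\psi|\lesssim|y|^2$. By \eqref{euclid}, we conclude that
\begin{multline*}
\Big|\PV_{|y|<r_1}K\delta_y\psi\,dy\Big|+3\int_{|y|>r_1}|K||\delta_y\psi|\,dy+|\tilde V||\nabla\psi|\\
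\le C'(\jb x/t)^{1/5}\le C't^{-1/5}\psi(x).
\end{multline*}
With \eqref{diff} and \eqref{Kminus}, this gives $m'/m\le\frac1{2t}+C't^{-1/5}$, where $C'$ does not depend on $L$ or $\nu$. But $m'/m=\frac1{2t}+\frac45Lt^{-1/5}$, which is a contradiction for $L=2C'$.

This proves uniqueness. Continuous dependence follows from uniqueness and Lemma \ref{compact}.
\end{proof}

\subsection{Solutions in $H^2$}

Let $d=2$, and use the norm $\|f\|_{H^2}^2=\|f\|_{L^2}^2+\|\nabla^2f\|_{L^2}^2$. We can write
\[
\cN(f)=-\Lambda f+c_2\int(\omega-1)\,E_yf\,\frac{dy}{|y|^3},
\]
where $\|E_yf\|_{L^2}\lesssim\min(|y|^2,|y|)\|f\|_{H^2}$ and $|\omega-1|\lesssim\min(1,\|f\|_{H^2}/|y|)$. So $\cN:H^2\to L^2$ is bounded on bounded sets, and it is continuous by dominated convergence. In particular, a solution in $C([0,T];H^2)$ belongs to $C^1([0,T];L^2)$.

\begin{lemma}\label{monotone}
For each $M>1$ there is $\sigma\in(0,1/2)$ with the following property. If $\bar f\in C_c^\infty$ and $\|\bar f\|_{H^2}\le M-1$, then for all $f,\tilde f$ in the closed ball $\mathcal B\subset H^2$ of center $\bar f$ and radius $2\sigma$,
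\[
(\cN(f)-\cN(\tilde f),f-\tilde f)_{L^2}\le C_{\bar f}\|f-\tilde f\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{monotone}]
By density, the convexity of $\mathcal B$ and Lemma \ref{identity}, it suffices to show that $\iint K_f(\delta_yu)^2\ge-C_{\bar f}\|u\|_{L^2}^2$ for $f=\bar f+\phi\in\mathcal B\cap H^\infty$ and $u\in H^\infty$. We have
\[
D_f^3K_f\ge1-3|E_y\bar f|/|y|-3|E_y\phi|/|y| .
\]
The term $3|E_y\bar f|/|y|$ is bounded, and it is at most $1/2$ for small $|y|$. Its contribution is thus at most $\frac12\cD(u)+C_{\bar f}\|u\|_{L^2}^2$. It remains to prove that
\begin{equation}\label{mult}
\iint\frac{|E_y\phi|}{|y|}\,|\delta_yu|^2\,d\mu\le C_M\|\nabla^2\phi\|_{L^2}\,\cD(u).
\end{equation}

Let $y_j=2^jy$ and $q_j=\mm_{y_j}\delta_{y_j}u$. Since $\mm_{y_{j+1}}u-\mm_{y_j}u=q_j/2$, we have
\[
\delta_yu(x)=q_0(x)-\frac12\sum_{j<0}\big(q_j(x+y)-q_j(x)\big).
\]
Also $|E_y\phi|/|y|\le|\nabla\phi-\mm_y\nabla\phi|$. By \eqref{chain}, for $j\le0$ the mean of this function on any segment $[x,x+y_j]$ is at most $C(1+|j|)\|\nabla^2\phi\|_{L^2}$. We use Jensen's inequality for $q_j$, translate in $x$, and apply \eqref{weight}. For $i=0,1$, this gives
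\begin{align*}
\iint\frac{|E_y\phi(x)|}{|y|}\,|q_j(x+iy)|^2\,d\mu&\le C_M(1+|j|)^4\|\nabla^2\phi\|_{L^2}\iint|\delta_{y_j}u(x)|^2\,\omega(x,y_j)\frac{dx\,dy}{|y|^3}\\
&=C_M(1+|j|)^4\,2^j\,\|\nabla^2\phi\|_{L^2}\,\cD(u).
\end{align*}
The square roots are summable over $j\le0$, which proves \eqref{mult}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
(i) There are $f_0^n\in\cX$ which converge to $f_0$ locally uniformly and satisfy $\nabla^2f_0^n\to\nabla^2f_0$ in $L^2$. To get them, cut off the difference between $f_0$ and its best affine approximation on a large annulus, and mollify. By Section \ref{sec:sob}, the corresponding solutions satisfy \eqref{energy}. By Theorem \ref{thmA}, they converge locally uniformly to $f$. Their Hessians converge weakly, and the weights $D_{f^n}^{-3}$ converge locally uniformly on $\{y\ne0\}$. So \eqref{energy} follows by lower semicontinuity.

\medskip\noindent(ii) \emph{Uniqueness.} If two solutions in $C([0,T];H^2)$ agree at some time, they stay for a while in a ball $\mathcal B$ as in Lemma \ref{monotone}. By Gronwall's lemma they continue to agree. Hence they agree on $[0,T]$.

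\emph{Uniform bounds.} Let $M=\|f_0\|_{H^2}+2$, and let $\sigma=\sigma(M)$ be small. Choose $\bar f\in C_c^\infty$ such that $f_0$ lies in the open ball $\mathcal O\subset H^2$ of center $\bar f$ and radius $\sigma$. Let $f$ be a smooth solution with datum in $\mathcal O$. As long as $f\in\mathcal B$, Lemma \ref{embedding} and the bound $\|G_v\|_{L^2}\lesssim\|f\|_{\dot H^{3/2}}$ give
\[
\|hG_v\|_{L^2}\le2\sigma\|G_v\|_{L^\infty}+\|\nabla^2\bar f\|_{L^\infty}\|G_v\|_{L^2}\le C_M\,\sigma\,\cD(h)^{1/2}+C_{\bar f}.
\]
Moreover $\|\cN(f)\|_{L^2}$ and $(\nabla^2\cN(f),\nabla^2\bar f)_{L^2}=(\cN(f),\Delta^2\bar f)_{L^2}$ are bounded. By \eqref{H2}, if $\sigma$ is small enough,
\[
\frac d{dt}\|f-\bar f\|_{H^2}^2+\frac{c_2}4\cD(h)\le C_{\bar f}.
\]
Let $T=\sigma^2/C_{\bar f}$. On $[0,T]\cap[0,T^*)$ the solution stays in $\mathcal B$, and $\int\cD(h)\,dt$ is bounded. By \eqref{H3} and Lemma \ref{monotone}, any two such solutions satisfy
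\begin{equation}\label{two}
\|f(t)\|_{H^3}\le C\big(1+\|f(0)\|_{H^3}\big),\qquad \|f(t)-\tilde f(t)\|_{L^2}\le C\|f(0)-\tilde f(0)\|_{L^2},
\end{equation}
where from now on constants depend on $\mathcal O$. Since $H^3\subset C^{1,\alpha}$, Proposition \ref{smooth} gives $T^*>T$.

\emph{Existence and continuity.} We argue as Bona and Smith \cite{BS}. By \eqref{two}, the flow map extends to a map $\mathcal O\to C([0,T];L^2)$ which is Lipschitz for the $L^2$ distance. Let $f$ be the image of $f_0\in\mathcal O$. For dyadic $N$, let $\Pi_N$ be the Fourier projection on $\{|\xi|\le N\}$. For large $N$ we have $\Pi_Nf_0\in\mathcal O$, and we call $f^N$ the solution with this datum. For large dyadic $N_0$, uniformly in $t\in[0,T]$,
\begin{align*}
\|(1-\Pi_{N_0})f\|_{H^2}^2&\lesssim\sum_{N\ge N_0}\big(N^4\|f-f^N\|_{L^2}^2+N^{-2}\|f^N\|_{H^3}^2\big)\\
&\lesssim N_0^{-2}+\int\jb\xi^4\min\big(1,\jb\xi^2/N_0^2\big)|\hat f_0(\xi)|^2\,d\xi .
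\end{align*}
The right side tends to $0$ as $N_0\to\infty$, uniformly for $f_0$ in a compact subset of $\mathcal O$. Hence the flow map is continuous from $\mathcal O$ to $C([0,T];H^2)$. By the continuity of $\cN$, $f$ solves $(\cM)$.

\emph{Smoothing.} On $\mathcal B$ we have $\jb{\Delta_yf}\lesssim|y|^{-1/6}$ for $|y|\le1$, so $D_f^{-3}\gtrsim|y|^{-5/2}$ there. Let $Y=\|\nabla h\|_{L^2}^2$. By interpolation,
\[
\cD(\nabla h)\ge c\|\nabla h\|_{\dot H^{1/4}}^2-CY\ge cY^{5/4}-CY .
\]
So \eqref{H3} gives $Y'+cY^{5/4}\le C(1+\cD(h))Y$ for smooth solutions. This bounds $f^N$ in $H^3$ away from $t=0$, uniformly in $N$. Proposition \ref{smooth} then bounds all Sobolev norms, so $f\in C((0,T];H^\infty)$.

\medskip\noindent(iii) Since $H^2\subset\dot B^1_{\infty,\infty}$ and $C_c^\infty$ is dense in $H^2$, we have $\|S_y\Pi_Nf_0\|_{L^\infty}/|y|\to0$ as $y\to0$, uniformly in $N$. Also $\Pi_Nf_0\to f_0$ uniformly. Hence $\beta(\Pi_Nf_0)\le\eps_0$ for large $N$, and the solutions $f^N$ are global and flat. The constant velocities $(V_\infty,U_\infty)$ of their data converge to that of $f_0$. So, by Theorem \ref{thmA}, $f^N$ converges locally uniformly to the flat solution of $(\cM)$ with datum $f_0$. This solution therefore extends that of (ii).

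We have $|\Delta_y\Pi_Nf_0|\lesssim|y|^{-1/4}$. Lemma \ref{slopelemma} then gives $\jb p\lesssim1+t^{-1/4}\jb p^{1/2}$ for $p=\nabla f^N(x,t)$. So $\nabla f^N$ is bounded for $t\ge T/2$, uniformly in $N$. By the bound on $\gamma_t$, it is bounded in $C^\alpha$. Proposition \ref{smooth} now bounds $f^N$ in every $H^m$ on compact subintervals of $(T/2,\infty)$. The limit thus belongs to $C([0,\infty);H^2)\cap C((0,\infty);H^\infty)$.
\end{proof}

\end{document}
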